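\documentclass[a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newcommand{\K}{\mathbb K}
\newcommand{\Oo}{\mathcal O}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\f}{\mathfrak}
\newcommand{\lx}{\lessapprox}
\newcommand{\sz}[1]{\langle #1\rangle}

\title[Prime denominators beyond the exponent 1/3]{Diophantine Approximation with Prime Restriction in Number Fields beyond the Exponent $1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For Diophantine approximation with prime denominators, the Generalized Riemann Hypothesis gives the exponent $1/3$. Matom\"aki reached this exponent unconditionally over $\mathbb Q$, while the unconditional record in quadratic fields is $7/22$. We prove unconditionally that an exponent larger than $1/3$ is admissible in every number field, and that it can be chosen independently of the field. In real quadratic fields, we need no condition on the class number and no Diophantine restriction beyond irrationality. We apply an ideal version of Harman's sieve. Its arithmetic input comes from the fourth and sixth moments of sums of Kloosterman fractions. To bound these, we extend Young's large sieve for rationals to number fields.
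\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}
\subsection{History}
Let $\alpha$ be irrational. A classical problem asks for exponents $\nu$ such that $|\alpha-p/q|\le q^{-1-\nu+\varepsilon}$ has infinitely many solutions with $q$ prime. Vinogradov obtained $\nu=1/5$ and Vaughan $\nu=1/4$. Harman's sieve led to $3/10$ and $7/22$ (see \cite{Har}), Jia obtained $9/28$, and Heath-Brown and Jia \cite{HJ} used Kloosterman sums to get $16/49$. Matom\"aki \cite{Ma} then reached $1/3$, the exponent which the Generalized Riemann Hypothesis (GRH) yields. Irving \cite{Irv} passed $1/3$ for products of two primes. Leung and Sachpazis \cite{LS} passed it for primes, assuming Siegel zeros and $\alpha$ of finite type. They also report that Maynard obtained an exponent above $1/3$ over $\mathbb Q$ in unpublished notes, which we have not seen.

In a number field $\K$ of degree $d$, one approximates $\alpha\in\K\otimes\mathbb R$ and asks for infinitely many prime ideals $\f p=(q)$ such that, for some integer $p$ of $\K$,
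\begin{equation}\label{problem}
\left|\sigma(\alpha)-\frac{\sigma(p)}{\sigma(q)}\right|\le \N(\f p)^{-(1+\nu)/d}\quad\text{for all embeddings }\sigma:\K\to\mathbb C.
\end{equation}
Harman \cite{HarG} obtained every $\nu<7/22$ for $\mathbb Q(i)$. Baier and Technau \cite{BT} obtained $\nu<1/4$ for imaginary quadratic fields of class number 1. Baier and Mazumder \cite{BM} did the same for a family of real quadratic fields of class number 1, provided that $\alpha$ is ``good'' in a Diophantine sense. They asked for a method which treats all $\alpha$, and for a better exponent. For quadratic fields, the exponent was later raised to $7/22$ in \cite{BMT}, and to $1/3$ under GRH in \cite{BDM}. In this article we pass $1/3$ in all number fields.

\subsection{Notations}
\begin{itemize}
\item $\Oo$ is the ring of integers of $\K$, $\f d$ its different, and $\N$ the modulus of the norm. We put $\f a^*=(\f a\f d)^{-1}$, write $(\f a,\f b)$ for the greatest common divisor, and let elements stand for the ideals they generate.
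\item For $\xi\in\K_\infty=\K\otimes\mathbb R$ we put $\sz\xi=\max_\sigma|\sigma(\xi)|^d$. We write $\xi\approx X$ if $|\sigma(\xi)|^d\asymp X$ for all $\sigma$.
\item $e_\infty(\xi)=\exp(2\pi i\operatorname{Tr}\xi)$, and $e_{\f p}$ is the standard character of $\K_{\f p}$. Its conductor is $\f d^{-1}$, and $e_\infty\prod_{\f p}e_{\f p}=1$ on $\K$. We put $e_{\f c}=\prod_{\f p\mid\f c}e_{\f p}$.
\item $\widehat F(\xi)=\int F(y)e_\infty(-\xi y)\,dy$, where $\Oo$ has covolume 1.
\item A \emph{box} $\B\subset\K_\infty$ is given by inequalities $|\sigma(\xi-\xi_0)|\le R_\sigma$ with $R_\sigma=R_{\bar\sigma}$. We put $|\B|=\prod_\sigma R_\sigma$.
\item $x$ is large, and $A\lx B$ means $A\ll_\varepsilon x^\varepsilon B$. Implied constants may depend on $\K$, $\alpha$ and other fixed data. The letter $\delta$ denotes a positive constant which may change from line to line.
\end{itemize}

After multiplication by an element of $\K^\times$, a fractional ideal belongs to a fixed finite set and the radii of a given box are comparable. This has the following consequence, which we use throughout. If $|\B|=R\N(\f a)$, then $\B$ contains $O(R+1)$ points of any coset of $\f a$. If $\B$ is centered at 0, it contains $O(R)$ non-zero points of $\f a$, and at least one if $R$ is large. We also use the divisor bound for non-zero elements with $\sz n\le x^{O(1)}$, where units cost only a power of $\log x$.

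\subsection{Admissible $\alpha$}
We call $\alpha\in\K_\infty$ \emph{admissible} if there is no $\theta\in\K$ such that $\sigma(\alpha)=\sigma(\theta)$ for more than $d/2$ embeddings $\sigma$. For $d\le2$ this just means $\alpha\notin\K$.

\begin{Lemma}\label{scales}
If $\alpha$ is admissible, there are $c_0>0$ and arbitrarily large $Q$ such that no non-zero $(u,l)\in\Oo^2$ satisfies $\sz u\le c_0Q$ and $\sz{\alpha u-l}\le c_0/Q$.
\end{Lemma}
\begin{proof}
For $v=(u,l)\ne0$ put $h_Q(v)=\prod_\sigma\max\{|\sigma(u)|Q^{-1/d},|\sigma(\alpha u-l)|Q^{1/d}\}$. If the lemma fails, then $\inf_vh_Q(v)\to0$. For non-proportional $v,v'$ we have $1\le\N(\det(v,v'))\le2^dh_Q(v)h_Q(v')$. So for large $Q$, exactly one line in $\K^2$ contains vectors with $h_Q<2^{-d}$. By connectedness this line $\K v_0$ is independent of $Q$. On it $h_Q(v)\gg h_Q(v_0)$, whence $h_Q(v_0)\to0$. But $h_Q(v_0)\asymp Q^{1-2r/d}$, where $r$ counts the $\sigma$ with $\sigma(\alpha u_0-l_0)=0$. Thus $r>d/2$, a contradiction.
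\end{proof}

\subsection{Main result}
\begin{Theorem}\label{main}
There is an absolute constant $\eta>0$ with the following property. Let $\K$ be any number field and let $\alpha\in\K_\infty$ be admissible. Then there are infinitely many principal prime ideals $\f p$ such that \eqref{problem} holds with
$$\nu=\tfrac13+\eta$$
for some generator $q$ of $\f p$ and some $p\in\Oo$.
\end{Theorem}

In the setting of \cite{BM}, where the exponent was $-1/2-1/8+\varepsilon$ for good pairs, this reads as follows.

\begin{Corollary}
Let $\K$ be a real quadratic field with embeddings $\sigma_1,\sigma_2$, and suppose that $(x_1,x_2)\in\mathbb R^2$ is not a pair of conjugates from $\K$. Then for infinitely many prime ideals $\f p$ there are a generator $q$ of $\f p$ and $p\in\Oo$ with
$$\left|x_i-\frac{\sigma_i(p)}{\sigma_i(q)}\right|\le\N(\f p)^{-1/2-1/6-\eta/2}\quad\text{for }i=1,2.$$
\end{Corollary}

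Some condition on $\alpha$ is necessary. Suppose that $\sigma(\alpha)=\sigma(\theta)$ for $r\ge3d/4$ embeddings. Since $\N(\theta-p/q)\gg1/\N(q)$ unless $p/q=\theta$, the only solutions of large norm are trivial ones with $\alpha=\theta=p/q$. So admissibility cannot be weakened for $d=1,2,4$. We do not treat $d/2<r<3d/4$. The constant $\eta$ is small, and we have not computed a value for it.

We reduce the type II sum to Kloosterman fractions as Heath-Brown and Jia \cite{HJ} and Irving \cite{Irv} do over $\mathbb Q$. We then regard the resulting sums as a sparse subset of a complete family, indexed by all moduli and all numerators. The fourth moment over this family compensates for the sparseness and gives the range $[x^{1/3},x^{8/21}]$ in the limit $\eta\to0$. In the same way, the sixth moment gives a type I estimate beyond the level $x^{2/3}$. Both moments come from Theorem \ref{LS}, which for $\K=\mathbb Q$ and boxes centered at 0 is due to Young \cite{You}. We use no automorphic forms, and all numerical bounds in the sieve can be checked by hand.

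\section{Smoothed setup}\label{setup}
Put
$$H=x^{1/3+2\eta},\qquad E=H^3/x=x^{6\eta},$$
and let $x\to\infty$ through values for which $Q=\sqrt{xH}$ is as in Lemma \ref{scales}. For a given $M$ we shall always write
\begin{equation}\label{param}
N=x/M,\qquad D=N/H,\qquad J=HN/M=D^2E.
\end{equation}
We use the choice of $x$ only through the next lemma, which also holds for $\alpha/f$ if $f\in\mathbb N$ is fixed.

\begin{Lemma}\label{count}
Let $U/V\asymp xH$, and let $u,l$ run over fixed fractional ideals. There are $O(UV)$ non-zero pairs $(u,l)$ with $\sz u\ll U$ and $\sz{\alpha u-l}\ll V$. Of these, $O(UV(L^{-1/d}+(UV)^{-1/2d}))$ satisfy $\N(u)\ll U/L$.
\end{Lemma}
\begin{proof}
The points $(uQ^{-1/d},(\alpha u-l)Q^{1/d})\in\mathbb R^{2d}$, including the origin, have mutual distances $\gg1$ and lie in a cube of side $O((UV)^{1/2d})$. The last condition shortens one side by a factor $L^{1/d}$.
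\end{proof}

Fix $\phi\ge0$ in $C_c^\infty(\K_\infty)$ with $\int\phi=1$, and put
$$\Phi(n)=H\sum_{l\in\Oo}\phi\big(H^{1/d}(\alpha n-l)\big),\qquad \Delta(n)=\Phi(n)-1=\sum_{0\ne h\in\f d^{-1}}\widehat\phi(hH^{-1/d})e_\infty(\alpha hn).$$
Fix a non-zero $w_0\ge0$ in $C_c^\infty(1,2)$. By the unit theorem there is $w\ge0$ in $C_c^\infty(\K_\infty^\times)$ with $\sum_{\epsilon\in\Oo^\times}w(\epsilon\xi)=w_0(\N(\xi))$. As in \cite{BM}, we define weights on ideals by summing over generators:
$$\omega(\f n)=\sum_{(n)=\f n}w(nx^{-1/d}),\qquad\tilde\omega(\f n)=\sum_{(n)=\f n}w(nx^{-1/d})\Phi(n),\qquad\mathcal E=\tilde\omega-\omega.$$
Thus $\omega(\f n)=w_0(\N(\f n)/x)$ for principal $\f n$, and $\omega(\f n)=0$ otherwise. We shall prove the following.

\begin{Theorem}\label{smooth}
If $\eta>0$ is a sufficiently small absolute constant and $x$ is large, then
\begin{equation}\label{lower}
\sum_{\f p}\tilde\omega(\f p)\ge\frac1{50}\sum_{\f p}\omega(\f p)\gg\frac x{\log x}.
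\end{equation}
\end{Theorem}

\section{Harman's sieve for number fields}
We call $\ell(\f n)=21\log\N(\f n)/\log x$ the \emph{size} of $\f n$. Given a small $\lambda>0$, an integral ideal is \emph{rough} if all its prime factors have size at least $1-2\lambda$. Let $\psi$ be the indicator function of the rough ideals. Let $\mu_k$ be the measure on $(0,\infty)^k$ which, for each $k$-tuple of prime ideals, puts mass $\omega(\f p_1\cdots\f p_k)(\log x)/x$ at $(\ell(\f p_1),\dots,\ell(\f p_k))$. Define $\tilde\mu_k$ in the same way from $\tilde\omega$. By the prime ideal theorem in ideal classes, $\mu_k$ converges vaguely to an absolutely continuous measure on the hyperplane $\sum u_i=21$.

\begin{Theorem}\label{sieve}
If $\lambda$ is a sufficiently small absolute constant, then the following conditions imply \eqref{lower}.

{\rm(I)} For all coefficients $a_{\f m},c_{\f t}\lx1$,
$$\sum_{\ell(\f m)\le14-\lambda}\ \sum_{\ell(\f t)\le8/3-\lambda}a_{\f m}c_{\f t}\sum_{\f s}\psi(\f s)\mathcal E(\f{mts})\ll x^{1-\delta}.$$

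{\rm(II)} For each $k$, the measures $\mu_k$ and $\tilde\mu_k$ have the same vague limit on the open set of vectors which have a subsum in $(7+\lambda/2,8-\lambda/2)$.
\end{Theorem}

We prove this in the appendix. The next four sections establish (I) and (II).

\section{A large sieve for fractions}
\subsection{The inequality}
Let $\f a$ be a fractional ideal. The denominator of $r\in\K$ relative to $\f a$ is $\f b(r)=\{y\in\Oo:yr\in\f a\}$. If $\rho\in\K$ has denominator $\f c$ relative to $\f a^*$, put
$$\chi_\rho(r)=e_{\f c}(\rho r)\ \text{ if }(\f b(r),\f c)=1,\qquad\chi_\rho(r)=0\ \text{ otherwise}.$$
This function depends only on $\rho$ modulo $\f a^*$. We call it an \emph{$\f a$-character of conductor $\f c$}. By the Chinese remainder theorem, the formula defines such a character whenever $\rho\f{acd}$ has valuation 0 at all primes dividing $\f c$. Interchanging $\f a$ and $\f a^*$ defines $\chi_r(\rho)$, and we have the reciprocity law
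\begin{equation}\label{recip}
\chi_\rho(r)=\overline{\chi_r(\rho)}\,e_\infty(-\rho r).
\end{equation}

\begin{Theorem}\label{LS}
Let $B,C\ge1$ and $|\B|\le R\N(\f a)$. Let $\gamma_r$ be supported on $r\in\K\cap\B$ with $\N(\f b(r))\le B$. Then, summing over the $\f a$-characters with $\N(\f c)\le C$,
$$\sum_\chi\Big|\sum_r\gamma_r\chi(r)\Big|^2\ll_{\K,\varepsilon}\big(BC(R+R^{-1})\big)^\varepsilon(C^2+B^2R)\sum_r|\gamma_r|^2.$$
\end{Theorem}

Like \cite{You}, the proof uses divisor switching and a recursion modeled on Heath-Brown's quadratic large sieve \cite{HB}. The law \eqref{recip} makes our problem self-dual, so that one recursion suffices.

\begin{proof}
Let $\LL(C,B,R)$ be the best constant over all $\f a$ and $\B$. Put $X=B^2R$ and assume $\|\gamma\|_2=1$. In this proof $\lx$ hides the $\varepsilon$-factor of the theorem. Cutting up $\B$ shows that bounded factors in $R$ are immaterial.

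\emph{Step 1: The projective line.} The ideal $\f D=(r-r')\f b(r)\f b(r')\f a^{-1}$ is integral. Hence a box of volume $cB^{-2}\N(\f a)$, with $c$ small, contains at most one of our points $r$, and there are $O(X+1)$ points in all. Identify $\f a$ with $\Oo$ locally. Then $\f q\mid\f D$ means that $r,r'$ have the same image in $\mathbb P^1(\Oo/\f q)$, a set with $\iota(\f q)=\N(\f q)\prod_{\f p\mid\f q}(1+1/\N(\f p))$ elements. Define kernels $P_{\f c}$ by
$$\iota(\f q)1_{\f q\mid\f D}=\sum_{\f c\mid\f q}P_{\f c}(r,r').$$
For the uniform probability measure, $P_{\f c}$ is the kernel of the projection onto those functions on $\mathbb P^1(\Oo/\f c)$ which are orthogonal to all functions of lower level. The characters of conductor $\f c$ lie in this space, are orthogonal, and have norm at most 1. So by Bessel's inequality, their contribution is at most
$$P_{\f c}[\gamma]:=\sum_{r,r'}\gamma_r\overline{\gamma_{r'}}P_{\f c}(r,r').$$
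Let $\LL'(C,B,R)$ be the supremum of $\sum_{\N(\f c)\le C}P_{\f c}[\gamma]$. The divisor bound gives $\sum_{\f c}|P_{\f c}(r,r')|\lx C$ for $r\ne r'$. Hence
\begin{equation}\label{base}
\LL\le\LL'\lx C^2+CX.
\end{equation}

\emph{Step 2: Reciprocity.} We claim that
\begin{equation}\label{dual}
\LL(C,B,R)\ll R\,\LL(B,C,1/R).
\end{equation}
We argue as in Gallagher's lemma. By duality we must bound $\sum_{r\in\B}|S(r)|^2$, where $S(r)=\sum_{\rho\bmod\f a^*}\beta_\rho\chi_\rho(r)$. We may assume $|\B|=R\N(\f a)$. Choose $U$, supported in the centered box with radii $c/R_\sigma$, such that $|\widehat U|\ge1/2$ on $\B$ and $\int|U|^2\ll|\B|$. Extend $\beta$ periodically and put
$$F_r(\xi)=\sum_{\rho\in\K}\beta_\rho\overline{\chi_r(\rho)}U(\xi-\rho).$$
This depends only on $r$ modulo $\f a$. By \eqref{recip}, the function $F_r(\xi)e_\infty(-r\xi)$ is $\f a^*$-periodic, and its integral over a period is $\widehat U(r)S(r)$. Bessel's inequality in each class modulo $\f a$ gives
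$$\sum_{r\in\B}|S(r)|^2\ll\frac1{\N(\f a)}\int_{\K_\infty/\f a^*}\sum_{r\bmod\f a}|F_r(\xi)|^2d\xi\ll\frac{\LL(B,C,1/R)}{\N(\f a)}\|\beta\|_2^2\int|U|^2,$$
which proves \eqref{dual}.

\emph{Step 3: Common factors.} We claim that
\begin{equation}\label{gcd}
\LL'(C,B,R)\lx\max_{1\le g\le\min(B,C)}g\,\LL(C/g,B/g,gR).
\end{equation}
Let $c_{\f q}=\sum_{\f e\mid(\f q,\f D)}\mu(\f q/\f e)\N(\f e)$ be the Ramanujan sum. Both $P$ and $c$ are multiplicative, and $P_{\f p^e}=(1+1/\N(\f p))c_{\f p^e}+1_{e=1}/\N(\f p)$. So it suffices to bound $\sum_{\N(\f q)\le C}|c_{\f q}[\gamma]|$.

Sort the terms by $\f g=(\f b(r),\f q)$ and $\f g'=(\f b(r'),\f q)$. Let $\f p^e\,\|\,\f q$, and let $i,i'$ be the exponents of $\f p$ in $\f g,\f g'$. If $i\ne i'$ or $i=i'=e$, then $c_{\f p^e}$ is a constant of modulus at most $\N(\f p)^{\min(i,i')}$. If $i=i'<e$, it is $\N(\f p)^i$ times the Ramanujan sum of $(r-r')\f g\f a^{-1}$ modulo $\f p^{e-i}$. Let $\f c$ be the product of these last moduli. Then
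$$c_{\f q}=\kappa\sum_\chi\chi(r)\overline{\chi(r')},\qquad|\kappa|\le\N((\f g,\f g')),$$
where $\kappa$ depends only on $\f q,\f g,\f g'$. Here $\chi$ runs over the characters of conductor $\f c$ for $\f a/\f g$, or equally for $\f a/\f g'$. The ideal $\f q/\f c$ is a multiple of $\f g$ and $\f g'$ composed of their prime factors, so it has $\lx1$ possible values. Fix it and apply Cauchy--Schwarz in $\chi$. Write $\gamma_{\f g}$ for the restriction of $\gamma$ to $\f g\mid\f b(r)$. We obtain the maximum in \eqref{gcd} times
$$\sum_{\f g,\f g'}\frac{\N((\f g,\f g'))}{\N(\f g\f g')^{1/2}}\|\gamma_{\f g}\|_2\|\gamma_{\f g'}\|_2\le\sum_{\f e}\Big(\sum_{\f h}\frac{\|\gamma_{\f{eh}}\|_2}{\N(\f h)^{1/2}}\Big)^2\lx1.$$

\emph{Step 4: Divisor switching.} Suppose that $C^2\ge X$ and that $\N(\f b(r))\asymp B$ on the support of $\gamma$. We claim that, for some $C'\asymp X/C$,
\begin{equation}\label{switch}
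\sum_{\N(\f c)\le C}P_{\f c}[\gamma]\lx C^2+\frac{C^2}X\max_{1\le T\le C'}T\,\LL'(C'/T,B,R/T).
\end{equation}
Take $W\ge0$ in $C_c^\infty(0,\infty)$ with $W(y)=W(1/y)$ and $W=1$ on $[2^{-d},2^d]$. As in the $\delta$-method \cite{DFI}, the sum
$$\sum_{\f q\mid\f D}\Big(W\Big(\frac C{\N(\f q)}\Big)-W\Big(\frac{\N(\f D)}{C\N(\f q)}\Big)\Big)$$
vanishes for $r\ne r'$ and is $O(C)$ for $r=r'$. With $f_{\f c}(Z)=\sum_{\f c\mid\f q}W(Z/\N(\f q))/\iota(\f q)$, this gives
$$\sum_{\f c}\sum_{r,r'}\gamma_r\overline{\gamma_{r'}}P_{\f c}(r,r')\big(f_{\f c}(C)-f_{\f c}(\N(\f D)/C)\big)\ll C.$$
Since $\N(\f D)\ll X$, the second $f_{\f c}$ vanishes for $\N(\f c)>C'$. The first is non-negative, and it is $\gg1/(C\log2C)$ for $\N(\f c)\le C$, as one sees from $\f q=2^k\f c$. It remains to bound the terms with $\N(\f c)\le C'$ and to multiply by $C$.

We have
$$f_{\f c}(Z)=\frac1{\iota(\f c)}\sum_{(\f e,\f c)=1}\frac{\mu(\f e)}{\iota(\f e)\N(\f e)}F\Big(\frac Z{\N(\f{ce})}\Big),\qquad F(y)=\sum_{\f j}\frac{W(y/\N(\f j))}{\N(\f j)}.$$
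By Mellin inversion, $F(y)$ is a constant plus $O(\min(1,y^{-2}))$, and the error keeps this bound under powers of $y\partial_y$. So $f_{\f c}$ is a constant plus a function $g_{\f c}$ with $(Z\partial_Z)^ig_{\f c}(Z)\ll_i1/(Z+\N(\f c))$. The constants cancel. The term $g_{\f c}(C)$ contributes $O(\LL'(C',B,R)/C)$, and the part $r=r'$ of the other term contributes $O(C')$.

For $r\ne r'$, insert smooth dyadic partitions of unity in $|\sigma(r-r')|\asymp R'_\sigma$, and restrict to $\N(\f c)\asymp C''$. Since $\N(\f D)\ge1$, there are $\lx1$ pieces. Write $\prod R'_\sigma=R\N(\f a)/T_1$, so that $T_1\gg1$. On this piece, the weight is $(C'/T_1+C'')^{-1}$ times a uniformly smooth function of $\sigma(r-r')/R'_\sigma$, $\N(\f b(r))/B$ and $\N(\f b(r'))/B$. Partition $\B$ into cells of dimensions $R'_\sigma$. Each cell interacts with $O(1)$ others, and a Fourier series separates $r$ from $r'$. As $P_{\f c}$ is positive semi-definite, the piece is
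$$\ll\frac{\LL'(C'',B,R/T_1)}{C'/T_1+C''}\ll\frac T{C'}\LL'(C'/T,B,R/T),\qquad T=\max\{1,\min(T_1,C'/C'')\}.$$
This proves \eqref{switch}.

\emph{Step 5: Iteration.} Put $Y=B^2\max(1,R)$. Suppose that $\LL\lx C^2+XY^\theta$ for all parameters. By \eqref{base}, this holds for $\theta=1$. Then \eqref{dual} and \eqref{gcd} give
$$\LL'(C,B,R)\lx X+C^2\big(C^2\max(1,1/R)\big)^\theta.$$
Inserted in \eqref{switch}, this yields the bound $C^2+X(XY/C^2)^\theta$. By positivity we may first increase $C$ until $C^2\ge XY^{\theta/(1+\theta)}$. Summing over dyadic ranges of $\N(\f b(r))$, we find that $\theta$ may be replaced by $\theta/(1+\theta)$. Iteration makes $\theta$ arbitrarily small.
\end{proof}

\subsection{Higher moments}
\begin{Lemma}\label{moment}
Let $g\in\{2,3\}$ and $C,T,R^{\pm1}\le x^{O(1)}$. Let $\B$ be centered at $0$ with $|\B|\le R\N(\f a)$. Let $\gamma(r,\f t)\lx1$ be supported on integral ideals $\f t$ with $\N(\f t)\le T$ and on non-zero $r\in\f a\f t^{-1}\cap\B$. For $\chi$ of conductor $\f c$ put $G(\chi)=\sum_{(\f t,\f c)=1}\sum_r\gamma(r,\f t)\chi(r)$. Then
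$$\sum_{\N(\f c)\le C}\sum_\chi|G(\chi)|^{2g}\lx(C^2+RT^{2g})\big(R(1+R)T^2\big)^g.$$
\end{Lemma}
\begin{proof}
Color each prime ideal red or blue, independently and with equal probability. The probability that all primes of $\f t$ are red and all primes of $\f c$ are blue is $1_{(\f t,\f c)=1}2^{-\upsilon(\f t)-\upsilon(\f c)}$, where $\upsilon$ counts distinct prime factors. By Jensen's inequality, we may therefore assume that $\f t$ is red and $\f c$ is blue, at a cost $\lx1$. Then $G(\chi)^g=\sum_r\Gamma_r\chi(r)$ with $r\in g\B$ and $\N(\f b(r))\le T^g$. By Theorem \ref{LS}, it suffices to show that $r_1+\dots+r_{2g}=0$ has $\lx(R(1+R)T^2)^g$ solutions in pairs $(r_i,\f t_i)$. Over $\mathbb Q$, bounds of this kind are due to Montgomery and Vaughan \cite{MV} and to Bloom and Maynard \cite{BlM}.

Let $\f b_i=\f b(r_i)$, $\f u_i=(\f b_i,\prod_{l<i}\f b_l)$ and $\f v_i=(\f b_i,\prod_{l>i}\f b_l)$ have norms in dyadic ranges $B_i,U_i,V_i$. The equation forces $\f b_i\mid\f u_i\f v_i$, and $r_i\ne0$ forces $RB_i\gg1$. Choosing the $\f b_i$ in order gives $\lx\prod B_i/U_i$ possibilities. Given these and $r_1,\dots,r_{i-1}$, the element $r_i$ is determined modulo $\f a/\f v_i$, so it has $O(RV_i+1)$ values. The same holds with $U$ and $V$ interchanged. The geometric mean of the two bounds is
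$$\prod_iB_i(R+1/U_i)^{1/2}(R+1/V_i)^{1/2}\ll\prod_iB_i(R^2+R)^{1/2}.$$
Finally, each $r_i$ occurs with $O(T/B_i)$ ideals $\f t_i$.
\end{proof}

\section{Treatment of the type II sum}
\begin{Proposition}\label{II}
Let $\kappa>0$ and $ST\asymp N$, and suppose that
$$D\ge x^\kappa,\qquad T\ge x^\kappa D^4E^3,\qquad S^2\ge x^\kappa D^5E^3.$$
Then for coefficients $a_m,b_s,c_t\lx1$ on $\Oo$,
$$T_{II}:=\sum_{m\approx M}\sum_{s\approx S}\sum_{t\approx T}a_mb_sc_t\Delta(mst)\ll x^{1-\kappa/9}.$$
\end{Proposition}

\subsection{Applying Cauchy--Schwarz}
Put $\beta_n=\sum_{st=n}b_sc_t$. With a suitable $W\ge0$ in $C_c^\infty(\K_\infty^\times)$,
$$|T_{II}|^2\lx M\sum_mW(mM^{-1/d})\Big|\sum_n\beta_n\Delta(mn)\Big|^2=M^2\sum_{j\in\f d^{-1}}\Omega(j)\mathcal C(j),$$
where
$$\Omega(j)=\frac1M\sum_mW(mM^{-1/d})e_\infty(\alpha jm),\qquad\mathcal C(j)=\sum_{\substack{hn-h'n'=j\\hh'\ne0}}\beta_n\overline{\beta_{n'}}\widehat\phi(hH^{-1/d})\overline{\widehat\phi(h'H^{-1/d})}.$$
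We show that the sum over $j$ is $\lx N^2x^{-\kappa/4}$. The divisor bound gives $\mathcal C(0)\lx HN=N^2/D$. A term $j\ne0$ is negligible unless $\sz j\lx HN$ and $\sz{\alpha j-l}\lx1/M$ for some $l\in\f d^{-1}$. By Lemma \ref{count}, these $j$ form a set $\mathcal J$ with $|\mathcal J|\lx J\le T$. For each of them, removing the condition $hh'\ne0$ changes $\mathcal C(j)$ by $\lx N$. The total change is $\lx JN\ll N^2/S$, which is acceptable.

\subsection{Applying Poisson summation}
The unrestricted sum over $h,h'$ is the $j$-th Fourier coefficient of $\Phi(mn)\Phi(mn')$, viewed as a function of $\theta=\alpha m\in\K_\infty/\Oo$. Substituting $\theta=(l+yH^{-1/d})/n'$, we find that it equals
\begin{equation}\label{poisson}
\frac H{\N(n')}\sum_{k\in\Oo}\ \sum_{\substack{l\bmod n'\\nl\equiv k}}e_\infty\Big(-\frac{jl}{n'}\Big)\int\phi(y)\phi\Big(\frac{kH^{1/d}+ny}{n'}\Big)e_\infty\Big(-\frac{jy}{n'H^{1/d}}\Big)dy.
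\end{equation}
Only $\sz k\ll D$ can contribute. Put $\f g=(n,n')$, $\f e=(n',j\f d)$ and $\f c=n'/\f e$. The sum over $l$ vanishes unless $\f g\mid k$ and $\f g\mid\f e$. In that case, evaluating it prime by prime gives $\N(\f g)e_{\f c}(jk/nn')$.

Consider first $k=0$. Restoring $j=0$ costs $\lx HN$. The sum over all $j$ can then be evaluated by Fourier inversion, and is
$$\lx\frac{H^2}M\sum_{n,n'\approx N}\#\{(m,u):m\approx M,\ u\in\f g^{-1},\ \sz{\alpha m-u}\ll1/HN\}.$$
For $\N(\f g)\asymp G$ choose $g\in\f g$ with $g\approx G$. Lemma \ref{count}, applied to $(gm,gu)$, shows that there are $\lx G^2/J$ triples $(\f g,m,u)$. Each arises from $O(N^2/G^2)$ pairs $n,n'$. So the terms $k=0$ contribute $\lx H^2N^2/MJ=HN$.

\subsection{Applying the fourth moment}
Now let $k\ne0$ and $j\in\mathcal J$, and write $n=st$. Fix $\f e$, $\f a=(s,n')$ and $\f h=\f g/\f a$, so that $\f{ah}\mid\f e$. The conditions on $k$ and $t$ are that $k\in\f g$, and that $\f t=t/\f h$ is integral and coprime to $\f c$ and to the fixed ideal $\f e/\f g$. The phase is $\chi(r)$, where
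$$r=k/t\in\f a\f t^{-1},\qquad\chi(r)=e_{\f c}\Big(\frac j{sn'}\,r\Big).$$
This $\chi$ is an $\f a$-character of conductor $\f c$, because $s/\f a$ and $j\f d/\f e$ are coprime to $\f c$.

The second factor $\phi$ in \eqref{poisson} is a uniformly smooth function of $(kD^{-1/d},tT^{-1/d})$ on a bounded set. After expanding it in a Fourier series, the sum over $k,t$ becomes a sum $G(\chi)$ as in Lemma \ref{moment}, with coefficients independent of $j,s,n',y$. Here $R\asymp D/(T\N(\f a))\le1$ and $\N(\f t)\ll T/\N(\f h)$. Hence
$$\sum_\chi|G(\chi)|^4\lx(N^2+DT^3)\big(DT/\N(\f a\f h^2)\big)^2.$$

Let $A(\chi)$ be the number of triples $(j,s,n')$ which produce $\chi$, and let $J_{\f e}=\#\{j\in\mathcal J:\f e\mid j\f d\}$. Then $\sum A(\chi)\ll J_{\f e}SN/\N(\f{ae})$. The conductor determines $n'$ up to $O(1)$ choices. If $(j,s,n')$ and $(j_1,s_1,n')$ give the same character, then $\f c\mid(js_1-j_1s)\f d$. Treating $js_1=j_1s$ and $js_1\ne j_1s$ separately, the divisor bound gives
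$$\sum A(\chi)^2\lx JSN+(JS)^2\ll JSN.$$
By H\"older's inequality, the contribution of $(\f a,\f h,\f e)$ is
\begin{align*}
&\lx\frac{\N(\f g)}D\Big(\sum A\Big)^{1/2}\Big(\sum A^2\Big)^{1/4}\Big(\sum|G|^4\Big)^{1/4}\\
&\lx\Big(\frac{J_{\f e}}{\N(\f e)}\Big)^{1/2}\Big(\frac TD\Big)^{1/2}J^{1/4}(SN)^{3/4}(N^2+DT^3)^{1/4}.
\end{align*}
Since $\sum_{\f e}J_{\f e}\lx J$, Cauchy--Schwarz shows that the first factor sums to $\lx J^{1/2}$. By \eqref{param}, the total is
$$\lx N^2\Big(\frac{D^4E^3}T+\frac{D^5E^3}{S^2}\Big)^{1/4}\ll N^2x^{-\kappa/4}.$$
This proves Proposition \ref{II}.

\section{Bounding the type I sum}
In this section $\f l\supseteq\Oo$ is a fixed fractional ideal, and $w$ is any function in $C_c^\infty(\K_\infty^\times)$. Poisson summation in $l$, followed by Lemma \ref{count} with $u=hm$, $U=HM$ and $V=M/x$, gives the classical estimate
\begin{equation}\label{classical}
\sum_{m\approx M}\Big|\sum_{l\in\f l}w(mlx^{-1/d})\Delta(ml)\Big|\lx HM.
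\end{equation}
We need to go beyond it.

\begin{Proposition}\label{I}
Let $\kappa>0$, $M\ge x^{1/2}$, $D\ge x^\kappa E$ and $T^6\le x^{-\kappa}N^2/E$. Then for $c_t\lx1$,
$$\sum_{m\approx M}|Z(m)|\ll x^{1-\delta},\qquad Z(m):=\sum_{t\approx T}c_t\sum_{l\in\f l}w(mtlx^{-1/d})\Delta(mtl).$$
\end{Proposition}

In the proof, $C=(HN)^{1/2}$, and $L$ is a sufficiently small fixed power of $x$.

\subsection{Excluding some $m$}
Let $A(m)$ count the non-zero $(n,l')\in\f l\times\Oo$ with $\sz n\ll N$ and $\sz{\alpha mn-l'}\ll1/H$. Then $Z(m)\lx N+HA(m)$. If these points span $\K^2$, a bounded dilate of the region contains $2d$ independent lattice points, so $A(m)\ll D$. If they lie on a line and $A(m)\asymp A$, that line contains a non-zero point with $\sz n\ll N/A$ and $\sz{\alpha mn-l'}\ll1/HA$. By Lemma \ref{count}, this happens for $\lx MD/A^2$ values of $m$. So for any set $\mathcal M$ of $m\approx M$,
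\begin{equation}\label{trivial}
\sum_{m\in\mathcal M}|Z(m)|\lx N|\mathcal M|+x/D.
\end{equation}

By Minkowski's theorem, there are $b,c\in\Oo$ with $0<\sz c\ll C$ and $\sz{c\alpha m-b}\ll1/C$. Multiplying by a short element of $(b,c)^{-1}$, we may assume that the ideal $(b,c)$ has bounded norm. By Lemma \ref{count} with $u=mc$, we have $\N(c)\le C/L$ for only $\lx M(L^{-1/d}+M^{-1/2d})$ values of $m$. We discard these by \eqref{trivial}. For the others, every $|\sigma(c)|^d$ equals $CL^{O(1)}$. Put $\beta=\alpha m-b/c$.

\subsection{Applying Poisson summation}
Let $\f c_0$ be the denominator of the ideal $(b/c)\f l$. Then $\f e=c/\f c_0$ lies in a fixed finite set of fractional ideals. Put $\f g=(t,\f c_0)$, $\f c=\f c_0/\f g$ and $\f t=t/\f g$, so that $(\f t,\f c)=1$. In $\Phi(mn)$, with $n\in t\f l$, write $\alpha mn-l'=y/c+\beta n$, where $y=bn-cl'$. Then $y$ runs over $c\f c^{-1}=\f{eg}$. For given $y$, the variable $n$ runs over a coset $n_0+t\f{lc}$, with weight
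$$F_y(n)=Hw(mnx^{-1/d})\phi\big(H^{1/d}(y/c+\beta n)\big).$$
Only $\sz y\ll D^{1/2}$ can contribute, and each $y$ occurs with $O(LD^{1/2})$ elements $n\in\f l$. So the terms with $y=0$ or $\N(\f g)>L^2$ contribute $\lx N/L$ to $Z(m)$. The same bound holds for the terms with $\N(\f g)>L^2$ coming from the $-1$ in $\Delta=\Phi-1$. For the remaining terms we use
$$\sum_{n\in n_0+t\f{lc}}F_y(n)=\frac1{\N(t\f{lc})}\sum_{k\in\f{eg}\f l^*}\widehat F_y\Big(\frac k{tc}\Big)e_\infty\Big(\frac{kn_0}{tc}\Big).$$
In the term $k=0$ we restore $y=0$, at a total cost $\lx L^3ND^{-1/2}$, and apply Poisson summation in $y$. Since $\N(\f c)/H\gg D^{1/2}L^{-3}$, the result is $\N(t\f l)^{-1}\int w(m\xi x^{-1/d})d\xi$ up to a negligible error. This cancels the contribution of the $-1$.

The terms $k\ne0$ are negligible unless $\sz k\le L^{O(1)}TD^{-1/2}$. The element $kn_0/tc$ lies in $\f d^{-1}$ locally at all primes not dividing $\f c$. At primes dividing $\f c$, we may replace $n_0$ by $y/b$. So the phase is $\chi(r)$, where
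$$r=\frac{yk}t\in\f a\f t^{-1},\qquad\f a=\f e^2\f g\f l^*,\qquad\sz r\le L^{O(1)},\qquad\chi(r)=e_{\f c}\Big(-\frac r{bc}\Big).$$
As $b\f l=\f e$ at the primes dividing $\f c_0$, this is an $\f a$-character of conductor $\f c$.

\subsection{Applying the sixth moment}
Fix $\f e$ and $\f g$, in $O(L^2)$ ways. Then $\chi$ determines $c$ up to $\lx1$ units, and given $c$ it determines $b$ modulo $\f c$. If $m$ and $m_1$ have the same $b/c$ modulo $\Oo$, then $\sz{\alpha(m-m_1)-l'}\le L^{O(1)}/HN$ for some $l'\in\Oo$. Since $M\le HN$, Lemma \ref{count} shows that each $\chi$ arises from $L^{O(1)}$ values of $m$.

Next we remove the dependence of the weight on $m$. We have
$$\widehat F_y(k/tc)=H\N(c)\int w(mc\xi x^{-1/d})\phi\big(H^{1/d}(y/c+c\beta\xi)\big)e_\infty(-k\xi/t)\,d\xi.$$
Here $\xi$ lies in a box of volume $L^{O(1)}N/C$ which does not depend on $m$. Apply Fourier inversion in $y$ to the factor $\phi$. This writes $\widehat F_y(k/tc)$ as an integral of $e_\infty(y\zeta-k\xi/t)$ over $(\zeta,\xi)$. The density is dominated by one function, independent of $m$, of total mass $L^{O(1)}HN$.

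H\"older's inequality and Lemma \ref{moment}, with $g=3$ and $R=L^{O(1)}$, now bound the contribution of $k\ne0$ to $\sum_m|Z(m)|$ by
$$L^{O(1)}\frac{HN}{TC}M^{5/6}(C^2+T^6)^{1/6}T=L^{O(1)}x\Big(\frac ED+\frac{ET^6}{N^2}\Big)^{1/6}.$$
This proves Proposition \ref{I}.

\section{Conclusion}
\subsection{Sums over ideals}
Let $\lambda$ be as in Theorem \ref{sieve}, and let $\eta$ be small in terms of $\lambda$. Consider
$$\Sigma=\sum a_{\f m}b_{\f s}c_{\f t}\mathcal E(\f{mst})$$
over norms of order $M,S,T$, with coefficients $\lx1$. Put $\nu=21\log N/\log x$. We claim that $\Sigma\ll x^{1-\delta}$ in each of the following cases.
\begin{itemize}
\item[(a)] $b_{\f s}=1$ without restriction on $\f s$, and $\ell(\f{mt})\le13.5$.
\item[(b)] $b_{\f s}=1$ without restriction on $\f s$, $\nu\in[7+\lambda/3,10.5]$ and $\ell(\f t)\le\nu/3-\lambda/4$.
\item[(c)] $\nu\in[7+\lambda/3,8-\lambda/3]$ and $S,T\gg N^{5/16}$.
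\end{itemize}
Fix the classes of $\f m$ and $\f t$. With fixed integral ideals $\f c_1,\f c_2$, write $\f m\f c_1=(m)$ and $\f t\f c_2=(t)$, where $m\approx M$ and $t\approx T$. The generators of $\f{mst}$ are $mts$, where $s$ generates $\f s\f l$ and $\f l=(\f c_1\f c_2)^{-1}$. In (a) and (b), $s$ runs over all of $\f l$, so \eqref{classical} and Proposition \ref{I} apply. They also apply to $b_{\f s}=\log\N(\f s)$, since $w(\xi)$ may be multiplied by $\log\N(\xi)$.

In (c), we make $s$ integral by replacing $\alpha$ by $\alpha/f$, and we remove $w$ by Mellin inversion on $\K_\infty^\times$. By symmetry let $T\ge S$. As $\nu-7\le\nu/8-7\lambda/24$, we have $D\le N^{1/8}x^{-\lambda/72}$. Together with $T\gg N^{1/2}$ and $S^2\gg N^{5/8}$, this gives the hypotheses of Proposition \ref{II}. The conditions on $\eta$ involve only $\lambda$.

\subsection{Proof of (I)}
Fix a total order $\prec$ on the prime ideals which refines the order by norm. Write $\psi(\f s)=\sum\mu(\f e)$, where $\f e\mid\f s$ is composed of primes of size less than $1-2\lambda$. List the primes of $\f e$ in decreasing order, and attach them to $\f m$ one at a time until $\ell(\f m)\ge13+\lambda$. If they run out first, then (a) or (b) applies.

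Otherwise $\nu\in[7+\lambda,8-\lambda]$, up to $o(1)$. Fix the dyadic range of the new $\f m$, and attach the next primes to $\f t$ until $\N(\f t)\ge N^{5/16}$. If they run out first, then (b) applies. If not, then $\ell(\f t)\le\max(5\nu/16+1,8/3)<\nu/2$, and (c) applies.

The resulting conditions between different variables are boundedly many inequalities between ranks of primes in the order $\prec$. They are removed in the usual way by \cite[Lemma 2.2]{Har}, at the cost of a power of $\log x$. In cases (a) and (b) they do not involve the free variable.

\subsection{Proof of (II)}
Both measures are positive and concentrated within $O(1/\log x)$ of the hyperplane $\sum u_i=21$. We work near a point of it which has a subsum $\nu\in(7+\lambda/2,8-\lambda/2)$. Either a part of this subsum lies in $[0.32\nu,0.68\nu]$, or one of its terms $u_i$ exceeds $0.68\nu$. In the first case, (c) shows that the measures agree asymptotically on all small boxes near the point.

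In the second case it suffices to restrict all primes but the $i$-th to small intervals of sizes. We must then bound $\sum a_{\f m}c_{\f t}\sum_{\f p}\mathcal E(\f{mtp})$, with non-negative coefficients and $T\le N^{0.32}$. In each dyadic range, replace the weight 1 on $\f p$ by $\Lambda(\f p)/\log(N/T)$. This changes the sums with $\omega$ and $\tilde\omega$ by factors $1+O(1/\log x)$. Higher prime powers contribute $O(x^{1-\delta})$, by (a) with $\f m$ as the free variable. So it suffices to save a power of $x$ in the sum with $\Lambda$.

We use Vaughan's identity with $U=N^{0.325}/T$, which on ideals of norm exceeding $U$ reads
$$\Lambda=\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*(\Lambda_{>U}*1).$$
In the first two terms, join all factors but the last to $\f t$. In the third, join the smaller of the two factors to $\f t$. If the new $\f t$ has norm $O(N^{0.325})$ and the remaining variable is free, then (b) applies. In all other cases $N^{0.325}\ll\N(\f t)\ll N^{0.66}$, and (c) applies. This proves (II), and with it Theorem \ref{smooth}.

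\section{Unsmoothing}
By Lemma \ref{scales} and Theorem \ref{smooth}, there are arbitrarily large $x$ for which some prime ideal has $\tilde\omega(\f p)>0$. It has a generator $q\approx x$ with $\sz{\alpha q-p}\ll1/H$ for some $p\in\Oo$. Hence $\sz{\alpha-p/q}\ll\N(\f p)^{-4/3-2\eta}$, and Theorem \ref{main} follows.

\section{Appendix: Proof of the sieve result}
We use Buchstab iterations and one reversal of roles, as in \cite{Har}.

\subsection{The decomposition}
Let $x<\N(\f n)<2x$. Call $\f n$ \emph{split} if it has a divisor of size in $[7+\lambda,8-\lambda]$. Let $\psi(\f m,\f p)$ be the indicator function of the integral ideals $\f m$ with no prime factor $\prec\f p$. For rough primes $\f p_1\succ\dots\succ\f p_k$ with $\N(\f p_1)\le\sqrt{2x}$, put
$$u_i=\ell(\f p_i),\qquad S_k=u_1+\dots+u_k,\qquad T_k=\psi(\f n/\f p_1\cdots\f p_k,\f p_k).$$
To \emph{expand} $T_k$ is to apply Buchstab's identity
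$$T_k=\psi(\f n/\f p_1\cdots\f p_k)-\sum_{\f p_{k+1}}T_{k+1}.$$
Put $y=8/3-\lambda$. Sums of the first term are covered by (I) if $S_k<13.5$, or if $S_{k-1}<13.5$ and $u_k<y$. In the latter case the condition $\f p_k\prec\f p_{k-1}$ is removed as before. We call sums covered by (I) \emph{computable}.

Up to computable sums, the indicator function $1_{\mathbb P}(\f n)$ of the primes equals $\sum T_2$. We distinguish four regions.
\begin{itemize}
\item[(A)] $u_1\ge7.5$ and $S_2\ge13.5$. Discard $T_2$.
\item[(B)] $u_1<7.5$ and $S_2\ge10.5-2\lambda$. Keep $T_2$ for the moment.
\item[(C)] $u_1<7.5$ and $S_2<10.5-2\lambda$. Expand $T_2$, and expand $T_3$ if $S_3<13.5$. Expand twice each $T_4$ with $S_4<13.5$ and $u_4<y$, and then twice each $T_6$ with $S_6<13.5$. Discard the remaining $T_4,T_6,T_8$.
\item[(D)] $u_1\ge7.5$ and $S_2<13.5$. Expand $T_2$, and expand $T_3$ if $u_3<y$. Expand twice each $T_4$ with $S_4<13.5$. Discard the remaining $T_4,T_6$.
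\end{itemize}
The discarded terms are non-negative. Two families of terms $-T_3$ remain. In both, write $\f n=\f p_1\f p_2\f p_3\f m$.

In (C) we have $S_3\ge13.5$. If $\f n$ is not split, then $\ell(\f m)<7+\lambda$. Hence $u_3>3.5+\lambda$, and $\f m$ is prime. Also $\ell(\f m\f p_3)>10.5$, so $\f m\succ\f p_3$. Thus $(\f m,\f p_3)$ is a pair in (B) with $T_2=\psi(\f p_1\f p_2,\f p_3)=1$. This assignment is injective. So these negative terms cancel against terms of (B), and we discard the rest of (B).

In (D) we have $u_3\ge y$, and we sift $\f p_1$ instead. The sum of these $T_3$ is at most the computable sum
\begin{equation}\label{reversal}
\sum_{\substack{\f p_2\succ\f p_3\\u_3\ge y}}\ \sum_{\substack{\ell(\f p_3\f m)\ge7.5\\\ell(\f p_2\f p_3\f m)\le13.6}}\psi(\f m,\f p_3)\psi(\f n/\f p_2\f p_3\f m).
\end{equation}

We have constructed a computable function $\rho$ with $\rho\le1_{\mathbb P}$ on non-split ideals. It is bounded and supported on rough ideals. As a function of the sizes of the prime factors, it is locally constant away from finitely many hyperplanes, which move by $o(1)$ with $x$. Applying (I) to $\rho$, and (II) to its restriction to split ideals, we get
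$$\sum_{\f p}\tilde\omega(\f p)\ge\sum_{\f n\text{ not split}}\rho(\f n)\tilde\omega(\f n)=\sum_{\f n\text{ not split}}\rho(\f n)\omega(\f n)+o\Big(\frac x{\log x}\Big)=(1-\Theta_\lambda+o(1))\sum_{\f p}\omega(\f p).$$
The loss $\Theta_\lambda$ is a finite sum of integrals over polytopes. It does not depend on $\K$ and is continuous at $\lambda=0$. So it suffices to prove $\Theta_0<0.98$.

\subsection{Bounding the loss}
From now on $\lambda=0$. All prime sizes exceed 1, they sum to 21, and no subsum lies in $[7,8]$ or $[13,14]$. Let $\varpi$ be Buchstab's function. Ideals of size $u$ whose primes have size at least $s$ have density
$$f(u,s)=\varpi(u/s)/s\le\max\{1/u,\ 4/(7s)\},$$
and the composite ones among them have density $f(u,s)-1/u$. By the prime ideal theorem in ideal classes, discarding $T_k$ costs
$$21\int f(u,u_k)\frac{du_1\cdots du_k}{u_1\cdots u_k},\qquad u=21-S_k.$$
We shall use that the integral of a convex function over a simplex is at most the volume times the mean of the values at the vertices. Products of reciprocals of positive linear functions are convex, and so are their maxima.

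\medskip
\emph{1. Regions (A) and (B).} In (A) the cofactor is prime, since $u<7<2u_2$. In (B) it has at most two prime factors, and the terms with two are exactly those used in the cancellation. In each region we therefore lose the products of three primes with one size $p\in(8,10.5)$ and two sizes below 7. By Chebyshev's inequality for oppositely monotone functions, each region costs
$$\int_8^{10.5}\frac{21}{p(21-p)}\log\frac7{14-p}\,dp\le\frac{\log(13/8)}{2.5}\Big(2.5+6\log\frac76-3.5\log2\Big)<0.194.$$

\emph{2. The terms $T_4$ in (C).} Those with $S_4<13$ have $u_4>8/3$. They cost at most $12(3/8)^5(7/3)^4/24^2<0.005$. For the others, $S_3<13$ and $u_1,u<7$.

Suppose that $u_2+u_3>8$. Then $(u_1,u_2,u_3)$ lies in the simplex of volume $1/9$ with vertices $(4,4,4)$, $(5,4,4)$, $(5,5,3)$ and $(\frac{13}3,\frac{13}3,\frac{13}3)$. The complementary factor is composite and has size in $(8,9)$. The cost is at most
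\begin{equation}\label{triple}
21\Big(\frac47-\frac19\Big)\cdot\frac1{36}\Big(\frac1{64}+\frac1{80}+\frac1{75}+\frac{27}{2197}\Big)<0.0145.
\end{equation}

Suppose that $u_2+u_3<7$. Then $u_1+u_4$, $u+u_4$ and $u_2+u_3+u_4$ exceed 7, hence 8. Together with $u_2>u_3>u_4$, these inequalities define a simplex of volume $2401/1728$. Its vertices $(u_1,u_2,u_3,u_4)$ are
$$(3,5,5,5),\quad(\tfrac{16}3,\tfrac83,\tfrac83,\tfrac83),\quad(\tfrac{23}3,\tfrac83,\tfrac83,\tfrac83),\quad(\tfrac{13}2,\tfrac{13}4,\tfrac{13}4,\tfrac32),\quad(\tfrac{13}2,5,\tfrac32,\tfrac32).$$
There $\max(21/u,12/u_4)/(u_1u_2u_3u_4)$ is at most $0.0187$, $0.0445$, $0.0310$, $0.0777$ and $0.1095$. The cost is less than $0.079$. In total, this item costs less than $0.099$.

\medskip
\emph{3. The majorant \eqref{reversal}.} Let $u=\ell(\f m)$ and $p=21-u_2-u_3-u$. We have $u_2>u_3>8/3$, $p>8$ and $u_3+u>8$. If the factor of size $p$ is prime, it gives a term of (D). So we lose only composite factors. Let $s$ be the size of the least prime of this factor.

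Suppose that $p-s>8$. The positive quantities $s-1$, $p-s-8$, $u_3+u-8$, $u_2-u_3$ and $u_3-8/3$ sum to $4/3$. They describe a simplex of volume $(4/3)^4/24$. The integrand is at most
$$\frac{12}{s^2u_2u_3}\max\Big\{\frac1{8-u_3},\frac4{7u_3}\Big\},$$
and at the vertices this is at most $0.067$, $0.362$, $0.362$, $0.242$ and $0.188$. The cost is less than $0.033$.

Suppose that $p-s<7$ and $u_2+u_3>8$. Then $u<5<2u_3$, so $\f m$ is prime. Up to the order of $u$ and $u_2$, the triple $(u,u_2,u_3)$ lies in the simplex of \eqref{triple}. The cost is less than $0.029$.

Suppose that $p-s<7$ and $u_2+u_3<7$. As $u<23/3$, we have $u<7$. So $s+u$ and $s+u_2+u_3$ exceed 7, hence 8. Adding these gives $s>(p-5)/2$. The integral over $p$ and $s$ is therefore at most
$$\int_8^{13-u_2}\Big(\frac8{7(p-5)}-\frac1p\Big)dp\le0.813-0.148u_2,$$
as one sees from the tangent to this concave function at $u_2=3.5$. Further, $21f(u,u_3)/u_3\le27/16$. So the cost is at most
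$$\frac{27}{16}\int_{8/3}^{13/3}\min\Big\{t-\frac83,\frac{13}3-t\Big\}\Big(\frac{0.813}t-0.148\Big)dt<0.102.$$
In total, this item costs less than $0.164$.

\medskip
\emph{4. The terms $T_4$ in (D) and $T_6$ in (C).} Let $1<s<r<8/3$ be the last two prime sizes, and let $13-v$ be the sum of the earlier ones. Then $v>0$, $r+s>v+1$ and $r,s\notin[v,v+1]$. So
$$v\in(0,s-1)\cup(s,r-1)\cup(r,r+s-1).$$
For given $v$ and $r$, the earlier primes have density at most
$$I(v,r)=\frac1{13-v}\log^+\frac{(5-v)(13-v-r)}{8r}+\frac3{4(13-v)}\Big(\log^+\frac{13-v-r}{3r}\Big)^3.$$
The first term, from (D), is $\int_r^{5-v}dt/(t(13-v-t))$. For (C), put $S=13-v$ and insert the factor $\sum u_i/S=1$. By symmetry the density is at most $(6S)^{-1}\int du_1du_2du_3/(u_1u_2u_3)$ over $u_i>r$ and $S_3<S-r$. This region lies in $u_1u_2u_3\le((S-r)/3)^3$, which gives the second term. Differentiation shows that $I$ decreases in both variables. The cost is at most
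$$21\iiint\varpi(u/s)I(v,r)\frac{dv\,dr\,ds}{rs^2},\qquad u=8+v-r-s.$$

First replace $\varpi$ by $4/7$. The middle interval for $v$ then costs at most $6I(1,2)(2/3)^3/6<0.026$. The other two cost at most
$$12\int_1^{8/3}I^*(r)\,d\vartheta(r),\qquad I^*(r)=I(0,r)+I(r,r),\qquad\vartheta(r)=\tfrac12\log^2r-\log r+1-\tfrac1r.$$
The following table gives upper bounds for $I^*(r)$ and for the increment of $\vartheta$ up to the next point, the last point being $8/3$.
$$\begin{array}{c|cccccccc}
r&1&1.2&1.4&1.6&1.8&2&2.2&2.4\\\hline
I^*&0.588&0.438&0.335&0.261&0.205&0.160&0.124&0.092\\
\text{increment}&0.0010&0.0049&0.0096&0.0140&0.0177&0.0208&0.0233&0.0341
\end{array}$$
Since $I^*$ decreases, these two intervals cost less than $0.272$.

We can have $\varpi(u/s)>4/7$ only if $v<s-1$. The excess is then at most $\frac3{56}(11s+4r-32)^+$. This function is supported on a triangle of area $32/165$ in $r>2$, on which its mean is $1/7$. The additional cost is at most $3\cdot\frac{32}{165}\cdot\frac18I(0,2)<0.008$. In total, this item costs less than $0.306$.

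\medskip
\emph{5. The terms $T_6$ in (D) and $T_8$ in (C).} Here $u/u_k\ge22/13$, so $21f(u,u_k)\le12.6$. In (D) we have $u_1>8$ and $S_4<13$. This region has volume $2^6/(6!\cdot54)$ and costs less than $0.0026$. In (C) we have $S_6<13$. The region $S_6<6+t$ has volume $t^8/(8!\cdot5!\cdot6^3)$, and $u_1\cdots u_8\ge S_6-6$. So the cost is at most $12.6\cdot8\cdot7^6/(8!\cdot5!\cdot6^3)<0.0114$.

\medskip
Adding the five items, we obtain
$$\Theta_0<0.388+0.099+0.164+0.306+0.014=0.971<0.98.$$
This proves Theorem \ref{sieve}. \qed

\begin{thebibliography}{99}
\bibitem{BDM} S. Baier, S. Das, E. A. Molla, \emph{Diophantine approximation with prime denominator in quadratic number fields under GRH}, Ramanujan J. (2024).
\bibitem{BM} S. Baier, D. Mazumder, \emph{Diophantine approximation with prime restriction in real quadratic number fields}, Math. Z. 299 (2021).
\bibitem{BMT} S. Baier, D. Mazumder, M. Technau, \emph{On the distribution of $\alpha p$ modulo one in quadratic number fields}, Unif. Distrib. Theory 16 (2021).
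\bibitem{BT} S. Baier, M. Technau, \emph{On the distribution of $\alpha p$ modulo one in imaginary quadratic number fields with class number one}, J. Th\'eor. Nombres Bordeaux 32 (2020).
\bibitem{BlM} T. F. Bloom, J. Maynard, \emph{A new upper bound for sets with no square differences}, Compos. Math. 158 (2022).
\bibitem{DFI} W. Duke, J. Friedlander, H. Iwaniec, \emph{Bounds for automorphic $L$-functions}, Invent. Math. 112 (1993).
\bibitem{Har} G. Harman, \emph{Prime-detecting sieves}, Princeton University Press, 2007.
\bibitem{HarG} G. Harman, \emph{Diophantine approximation with Gaussian primes}, Q. J. Math. 70 (2019).
\bibitem{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995).
\bibitem{HJ} D. R. Heath-Brown, C. Jia, \emph{The distribution of $\alpha p$ modulo one}, Proc. London Math. Soc. 84 (2002).
\bibitem{Irv} A. J. Irving, \emph{Diophantine approximation with products of two primes}, arXiv:1302.6061.
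\bibitem{LS} S.-K. Leung, S. Sachpazis, \emph{Diophantine approximation by primes and Landau--Siegel zeros}, arXiv:2609.30207.
\bibitem{Ma} K. Matom\"aki, \emph{The distribution of $\alpha p$ modulo one}, Math. Proc. Cambridge Philos. Soc. 147 (2009), 267--283.
\bibitem{MV} H. L. Montgomery, R. C. Vaughan, \emph{On the distribution of reduced residues}, Ann. of Math. 123 (1986).
\bibitem{You} M. P. Young, \emph{The large sieve for self-dual Eisenstein series of varying levels}, arXiv:2208.03358.
\end{thebibliography}
\end{document}
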